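\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{note}{Note}

\numberwithin{equation}{section}

\newcommand{\hz}{\hat\zeta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Zeros of Weng's Zeta Functions]
{The Riemann Hypothesis for Weng's Zeta Functions of the Rationals
in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Weng's conjecture that all zeros of the rank $n$ zeta
function of $\mathbb{Q}$ lie on the critical line, for every
$n\geq 2$. The conjecture was known for $n\leq 5$. For $n\geq 6$ we
show in addition that the zeros are simple, and we give an explicit
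sequence of points separating them. The proof brings Weng's sum over
the Weyl group to the two-term shape of a Bernstein-Szeg\"o
polynomial. It is unconditional.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
Over the past twenty-five years Weng has developed a theory of zeta
functions of higher rank, which rests on the one hand on moduli spaces
of lattices and on the other on root systems
\cite{wen:symmetries,wen:book}. Its central conjecture is that these
functions satisfy the Riemann hypothesis. Our aim here is to prove
this conjecture for the zeta functions of the rational field of rank
$n\geq 2$.

A Euclidean lattice of covolume one is called semistable if none of
its nonzero sublattices has covolume less than one, and the notion is
extended to all lattices by scaling. The rank $n$ zeta function of
$\mathbb{Q}$ is the meromorphic continuation of the integral
\begin{equation}\label{geom}
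\hz_{\mathbb{Q},n}(s)=\int \sum_{\mathbf{v}\in\Lambda\setminus\{0\}}
e^{-\pi\|\mathbf{v}\|^2}\,\text{covol}(\Lambda)^{s}\,\text{d}\Lambda ,
\qquad \Re s>1,
\end{equation}
taken over the semistable lattices of rank $n$ with respect to the
invariant measure. Up to constant factors, one finds for $n=1$ the
completed Riemann zeta function $\hz(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$,
and for $n=2$ the function $Z_2(2s)$, where
\begin{equation}\label{rank2}
s(s-2)Z_2(s)=s\hz(s)+(2-s)\hz(2-s).
\end{equation}
Weng's Riemann hypothesis asserts that all zeros of
$\hz_{\mathbb{Q},n}(s)$ have real part $1/2$. It was proved by
Lagarias and Suzuki for $n=2$ \cite{lag-suz:riemann}, by Suzuki for
$n=3$ \cite{suz:proof}, and by Ki for $n=4,5$ \cite{ki:zeros}. For
general $n$ it is known from the work of Ki, Komori and Suzuki that
all but finitely many zeros are simple and on the line
\cite{kks:zeros,wen:book}. To our knowledge the possibility of
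exceptional zeros has not been excluded for any $n\geq 6$. (For the
parallel conjecture concerning curves over finite fields, see Refs.
\cite{wen-zag:elliptic,wen:curves}.)

Equation \eqref{rank2} has the shape $c(x)e^{i\ell x}\pm
c(-x)e^{-i\ell x}$ familiar from the Bernstein-Szeg\"o polynomials
\cite{sze:orthogonal}. Van Diejen, de la Maza and Ryom-Hansen extended
these polynomials to root systems, by symmetrizing a product of
rank-one $c$-functions over the Weyl group \cite{dmr:bernstein}. Their
analysis shows that for weights sufficiently deep in the dominant cone
all terms of such a sum stay inside a saturated set, and that its
leading part comes from the vertices of this set. Weng's zeta function is a residue of a Weyl group sum
of the same kind, with $\hz(1+x)$ as rank-one $c$-function. The
residue is a sum over a string of arguments $s,s-1,\ldots,s-n+1$, and
we prove that its two endpoints govern the sum as soon as $\Im s$ is
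sufficiently deep. Near the wall $\Im s=0$ we use instead a positivity
property, which comes from a quadratic recurrence in the rank. The two
facts together account for every zero (cf. Theorems \ref{pos:thm},
\ref{form:thm} and \ref{rh:thm} below).

Section \ref{sec2} contains the precise statements. Their algebraic
part is proved in Section \ref{sec3}, the zeros are counted in Section
\ref{sec4}, and the estimates required for this count are collected in
Section \ref{sec5}.

\begin{note}
We write $\xi(s):=s(s-1)\hz(s)$, so $\xi(s)=\xi(1-s)$ and $\xi(1)=1$.
We use the product formula for $\xi$, the fact that its zeros satisfy
$0\leq\Re s\leq 1$, and the positivity of its even Taylor coefficients
at $s=1/2$. All of this can be found in Ref. \cite[Chs. 1,
2]{edw:riemann}.
\end{note}

\section{Weng's zeta functions for $SL_n$}\label{sec2}
Let $n\geq 2$. Throughout we abbreviate $m:=n-1$. For
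$\mathbf{x}=(x_1,\ldots,x_n)$ and a permutation $w=w_1\cdots w_n$ we
put $\mathbf{x}_w:=(x_{w_1},\ldots,x_{w_n})$. Weng's period for the
root system $A_{n-1}$ reads
\begin{equation}\label{period}
\omega(\mathbf{x})=\frac{1}{C(\mathbf{x})}\sum_{w\in S_n}
\frac{C(\mathbf{x}_w)}{\prod_{i=1}^{m}(x_{w_i}-x_{w_{i+1}}-1)},\qquad
C(\mathbf{x})=\prod_{i<j}\hz(1+x_i-x_j).
\end{equation}
Let $v_1:=1$ and $v_k:=\hz(2)\hz(3)\cdots\hz(k)$.

\begin{definition}
The \emph{$SL_n$ zeta function} is the iterated residue
\begin{equation}\label{Zdef}
Z_n(s):=v_m\,\hz(s)\operatorname*{Res}_{x_1-x_2=1}\cdots
\operatorname*{Res}_{x_{m-1}-x_m=1}\omega(\mathbf{x}),
\qquad s=1+x_1-x_n .
\end{equation}
We set $Z_1:=\hz$ and $\xi_n(s):=s(s-n)Z_n(s)$.
\end{definition}

By a theorem of Weng \cite{wen:symmetries}, \cite[Ch. 15]{wen:book},
the function $\hz_{\mathbb{Q},n}(s)$ \eqref{geom} is a nonzero
constant multiple of $Z_n(ns)$. In our variable the critical line is
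therefore $\Re s=n/2$.

To state the results we need the rational functions $R_0(x):=1$ and
\begin{subequations}
\begin{align}
R_k(x)&:=\sum_{\substack{p\geq 1,\ k_1,\ldots,k_p\geq 1\\
k_1+\cdots+k_p=k}}
\frac{(-1)^p\,v_{k_1}\cdots v_{k_p}}
{(x+k_1)(k_1+k_2)\cdots(k_{p-1}+k_p)}\label{Rdef}\\
&\phantom{:}=-\sum_{l=1}^k\frac{v_lR_{k-l}(l)}{x+l}\qquad(k\geq 1),
\label{Rpf}
\end{align}
\end{subequations}
together with the constants
\begin{equation}\label{beta}
\beta_k:=-\lim_{x\to\infty}xR_k(x)=\sum_{l=1}^kv_lR_{k-l}(l)
\qquad(k\geq 1).
\end{equation}
For instance $\beta_1=1$, $\beta_2=\frac{\pi}{6}-\frac12$ and
$\beta_3=\frac{\zeta(3)}{12}-\frac{\pi}{9}+\frac14$.

\begin{theorem}[Positivity]\label{pos:thm}
For $n\geq 1$ the function $\xi_n$ is entire, with
$\xi_n(n-s)=\xi_n(s)$ and $\xi_n(n)=n\beta_n$. All its even Taylor
coefficients at $s=n/2$ are positive. In particular $\xi_n(n/2)>0$ and
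$\beta_n>0$.
\end{theorem}

We may thus define
\begin{equation}\label{qdef}
q_k(y):=\frac{(y-k)R_k(-y)}{\beta_k},\qquad
\kappa_{k,b}:=\frac{\beta_b\beta_{k-b}}{\beta_k},\qquad
Y_b(s):=\frac{\hz(s-b)}{\hz(s)} .
\end{equation}

\begin{theorem}[Bernstein-Szeg\"o Form]\label{form:thm}
For $n\geq 2$ one has
\begin{subequations}
\begin{equation}\label{bsform}
\xi_n(s)=\beta_m\bigl(c_n(s)M(s)+c_n(n-s)M(n-s)\bigr),
\qquad M(s):=s\hz(s),
\end{equation}
where
\begin{equation}\label{cfun}
c_n(s):=q_m(s-1)-\frac1s\sideset{}{'}\sum_{1\leq b\leq m/2}
\kappa_{m,b}\,q_b(b-s)\,q_{m-b}(s-b-1)\,Y_b(s).
\end{equation}
\end{subequations}
The prime indicates that a term with $b=m/2$ is to be halved.
\end{theorem}

The function $M$ has neither zeros nor poles for $\Re s>1$. For
$n\geq 6$, let $\vartheta_n(t)$ be the continuous argument of
$M(n/2+it)$ with $\vartheta_n(0)=0$. By Stirling's formula
$\vartheta_n(t)\to+\infty$ as $t\to+\infty$.

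\begin{definition}
Put $\tau_0:=0$, and for $j\geq 1$ let $\tau_j$ be the largest
solution of
\begin{equation}\label{nodes}
\vartheta_n(\tau_j)=(j+\tfrac14)\pi ,
\end{equation}
so that $\tau_0<\tau_1<\tau_2<\cdots$. We call $t$ \emph{sufficiently
deep} if $t\geq\tau_1$.
\end{definition}

\begin{theorem}[Riemann Hypothesis]\label{rh:thm}
For $n\geq 6$ all zeros of $Z_n$ are simple and lie on the line
$\Re s=n/2$. They are of the form $n/2\pm i\gamma_j$,
$j=1,2,\ldots$, with $\tau_{j-1}<\gamma_j<\tau_j$.
\end{theorem}

Together with the cases $2\leq n\leq 5$ treated in Refs.
\cite{lag-suz:riemann,suz:proof,ki:zeros}, this shows that \emph{for
every $n\geq 2$ all zeros of $\hz_{\mathbb{Q},n}(s)$ lie on the line
$\Re s=1/2$.}

\begin{remark}{\em i.}
The analytic continuation and the functional equation in Theorem
\ref{pos:thm} are known \cite{wen:book,kom:functional}. So is the
positivity of $\beta_n$, which is, suitably normalized, the volume of
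the space of semistable lattices of covolume one
\cite{kim-wen:volume,wen:book}. Our proof recovers these facts along
the way. The point of the theorem is the positivity at $s=n/2$.
\end{remark}

\begin{remark}{\em ii.}
Writing a zeta function as one half plus its reflection is also the
starting point of Refs. \cite{lag-suz:riemann,ki:zeros,kks:zeros}.
What is added here is control of the factor $c_n$ in all ranks at once,
from the first node $\tau_1$ onwards.
\end{remark}

\begin{remark}{\em iii.}
The numerical input of the proof consists of
$\beta_2,\ldots,\beta_{15}$, which are explicit polynomials in
$\hz(2),\ldots,\hz(15)$, and of finitely many evaluations of explicit
expressions. These are recorded in Section \ref{sec5}. No zeros of
$\zeta$ and no values of $\zeta$ off the real axis are computed. The
constants are specific to $\mathbb{Q}$, and we make no claim about
other number fields or other root systems.
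\end{remark}

\section{Recurrences and Positivity}\label{sec3}
We begin by evaluating the residue \eqref{Zdef}. The following
proposition and its proof are the counterpart over $\mathbb{Q}$ of a
computation of Weng and Zagier for curves \cite{wen-zag:sln} (cf. also
Ref. \cite{moz-rei:moduli}).

\begin{proposition}[Expansion]\label{exp:prp}
For $n\geq 1$,
\begin{equation}\label{Zexp}
Z_n(s)=\sum_{b=0}^{m}R_b(s-b)\,R_{m-b}(1+b-s)\,\hz(s-b).
\end{equation}
\end{proposition}
\begin{proof}
Let $n\geq 2$. By the functional equation of $\hz$, the quotient
$C(\mathbf{x}_w)/C(\mathbf{x})$ is the product of
$\hz(x_i-x_j)/\hz(1+x_i-x_j)$ over the pairs $i<j$ such that $j$
precedes $i$ in the word $w$. The residue is taken at $x_i-x_n=s-i$
($1\leq i\leq m$). For generic $s$, the only singularities of the term
labeled by $w$ near this point are simple poles along hyperplanes
$x_i-x_{i+1}=1$ with $i<m$. Such a pole occurs iff $i+1$ either
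follows $i$ immediately or precedes $i$.

The words that contribute are therefore obtained as follows. One cuts
$1,\ldots,m$ into blocks of consecutive integers, lists the blocks in
decreasing order (each block remaining increasing), and inserts $n$
between two blocks or at one of the ends. Let $1,\ldots,b$ be the
letters to the right of $n$.

Two adjacent blocks of sizes $k,k'$ produce the denominator $-(k+k')$.
A block of size $k$ produces the denominator $-(s-b+k)$ when it
directly follows $n$, and $-(1+b-s+k)$ when it directly precedes $n$.
Next, replace $\hz(1)$ by the residue $1$. The product of
$\hz(j-i)/\hz(j-i+1)$ over all pairs $i<j$ in an interval of size $k$
then telescopes to $1/v_k$. Hence the inverted pairs among
$1,\ldots,m$ yield $v_m^{-1}\prod v_k$, with $k$ running over the
block sizes. The inverted pairs involving $n$ yield $\hz(s-b)/\hz(s)$.
Summation over the block sizes on either side of $n$ gives Eq.
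\eqref{Zexp}, in view of Eq. \eqref{Rdef}.
\end{proof}

The sum \eqref{Rdef} involves heavy cancellation. The next proposition
replaces it by a recurrence whose coefficients turn out to have one
sign. It is the recurrence for the Jost solution of a Schr\"odinger
operator whose potential is a power series in an exponential, cf. Ref.
\cite{gas:spectral}.

\begin{proposition}[Triangular Recurrence]\label{rec:prp}
For $k\geq 0$,
\begin{equation}\label{Rrec}
k(k+x)R_k(x)=-\sum_{j=1}^kj\beta_jR_{k-j}(x).
\end{equation}
\end{proposition}
\begin{proof}
Let $E_k(x)$ be the left side minus the right side, so $E_0=0$. For
$k\geq 1$ the rational function $E_k$ vanishes at infinity by Eq.
\eqref{beta}. By Eq. \eqref{Rpf} it has at most simple poles, at
$x=-l$ with $1\leq l\leq k$, and the residues are
\begin{equation*}
-v_l\Bigl(k(k-l)R_{k-l}(l)+\sum_{j=1}^{k-l}j\beta_jR_{k-l-j}(l)\Bigr)
=-v_lE_{k-l}(l).
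\end{equation*}
Hence $E_k=0$ by induction.
\end{proof}

\begin{proposition}[Recurrence in the Rank]\label{rank:prp}
For $n\geq 1$ one has $\xi_n(n-s)=\xi_n(s)$ and $\xi_n(n)=n\beta_n$.
For $n\geq 2$,
\begin{equation}\label{xirec}
(n-1)\xi_n(s)=\sum_{\substack{j,k\geq 1\\ j+k=n}}
j\beta_j\bigl(D_k(s)+D_k(n-s)\bigr),\qquad
D_k(s):=\frac{\xi_k(s)-\xi_k(k)}{s-k}.
\end{equation}
\end{proposition}
\begin{proof}
The substitution $s\to n-s$ interchanges the terms $b$ and $m-b$ of
Eq. \eqref{Zexp}. At $s=n$ the term $b$ has at most a simple pole,
coming from $R_{m-b}$ if $b<m$ and from $\hz$ if $b=m$. In both cases
the residue is $v_{n-b}R_b(n-b)$. These residues add up to $\beta_n$,
whence $\xi_n(n)=n\beta_n$.

Now multiply the term $b$ by $m-b$ and apply Eq. \eqref{Rrec} with
$k=m-b$ and $x=1+b-s$. Since $k+x=n-s$ does not depend on $b$, the sum
over $b$ becomes $(s-n)^{-1}\sum_{j=1}^{m}j\beta_jZ_{n-j}(s)$.
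Multiplication by $b$ instead gives the image of this expression under
$s\to n-s$. Adding the two, we obtain
\begin{equation*}
(n-1)\xi_n(s)=\sum_{j+k=n}j\beta_j
\Bigl(\frac{\xi_k(s)}{s-k}+\frac{\xi_k(n-s)}{j-s}\Bigr).
\end{equation*}
This is Eq. \eqref{xirec}, because $\sum_{j+k=n}jk\beta_j\beta_k
\bigl(\frac1{s-k}+\frac1{j-s}\bigr)=0$ by symmetry.
\end{proof}

Theorem \ref{pos:thm} now follows by induction, starting from
$\xi_1=\xi$. If it holds for $k$, then $D_k$ is entire and all its
Taylor coefficients at $k/2$ are positive. Indeed, with $z=s-k/2$ the
function $D_k$ is a series in the polynomials
$(z^{2r}-(k/2)^{2r})/(z-k/2)$, $r\geq 1$, with positive coefficients.
The Taylor coefficients remain positive when $D_k$ is expanded around
$n/2>k/2$. Equation \eqref{xirec} expresses $\xi_n$ as a positive
combination of the even parts of these expansions, which completes the
induction.

Theorem \ref{form:thm} is obtained by substituting Eq. \eqref{qdef}
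into Eq. \eqref{Zexp}. This gives
\begin{multline}\label{xiexp}
\beta_m^{-1}\xi_n(s)=q_m(s-1)M(s)+q_m(m-s)M(n-s)\\
-\sum_{b=1}^{m-1}\kappa_{m,b}\,q_b(b-s)\,q_{m-b}(s-b-1)\,\hz(s-b),
\end{multline}
and it remains to pair the terms $b$ and $m-b$.

For later use we note three consequences. In terms of $q_k$, Eq.
\eqref{Rrec} reads
\begin{equation}\label{qrec}
q_k(y)=1+\sum_{j=1}^{k-1}u_{k,j}\frac{q_j(y)}{y-j},\qquad
u_{k,j}:=\Bigl(1-\frac jk\Bigr)\kappa_{k,j}>0 .
\end{equation}
In particular $v_k/\beta_k=q_k(k)\geq 1$. Finally, at $s=n$ all terms
of Eq. \eqref{xirec} are nonnegative, since $D_k(0)=0$. Retaining only
the term $k=1$ gives the second of the inequalities
\begin{equation}\label{betaineq}
\beta_n\leq v_n,\qquad n(n-1)\beta_n\geq(\xi(n)-1)\beta_{n-1}.
\end{equation}

\section{Counting the zeros}\label{sec4}
In this section $n\geq 6$ is fixed. We first produce zeros on the
critical line, and then check that there is no room for others.

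\begin{proposition}[Alternation]\label{alt:prp}
For all $j\geq 0$ one has $(-1)^j\xi_n(n/2+i\tau_j)>0$.
\end{proposition}
\begin{proof}
The case $j=0$ is contained in Theorem \ref{pos:thm}. For $j\geq 1$
and $s=n/2+i\tau_j$ we have $n-s=\bar s$ and
$M(s)=(-1)^je^{i\pi/4}|M(s)|$. Equation \eqref{bsform} thus becomes
\begin{equation*}
\xi_n(s)=(-1)^j\sqrt2\,\beta_m|M(s)|\Re\bigl((1+i)c_n(s)\bigr).
\end{equation*}
The last factor is positive by Proposition \ref{deep:prp} (below).
\end{proof}

\begin{proposition}[Number of Zeros]\label{count:prp}
For $j$ large and $T=\tau_j$, the function $\xi_n$ has exactly $2j$
zeros in the square $|\Re s-n/2|<T$, $|\Im s|<T$, counted with
multiplicity.
\end{proposition}
\begin{proof}
Let $\mathcal{C}$ be the quarter of the boundary that runs from
$n/2+T$ via $n/2+T+iT$ to $n/2+iT$, and put $x:=\Re s-n/2$. All
estimates below are uniform on $\mathcal{C}$ as $j\to\infty$.

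By Lemma \ref{zeta:lem} (below) we have $Y_1=o(1)$, and also
$|\xi(s-b)|\leq|\xi(s-1)|$ for $1\leq b\leq m-1$. The latter
inequality holds for $b=m$ as well when $x\geq 1$. In all these cases
$Y_b=o(1)$. Since $q_k(y)\to 1$ as $y\to\infty$, Eq. \eqref{xiexp}
gives
\begin{equation*}
G(s):=\frac{\xi_n(s)}{\beta_mM(s)}=1+(1+o(1))\Theta(s)+o(1),\qquad
\Theta(s):=\frac{M(n-s)}{M(s)}=\frac{n-s}{s}Y_m(s),
\end{equation*}
with $\Theta=o(1)$ for $x\geq 1$. For $|x|\leq 1$ and $\Im s=T$,
Stirling's formula and the Euler product show that
$M'/M=\frac12\log T+O(1)$. For $0\leq x\leq 1$ it follows that
\begin{equation*}
\Theta(n/2+x+iT)=e^{-2i\vartheta_n(T)}\,T^{-x}e^{O(x)}=-iT^{-x}+o(1).
\end{equation*}
Hence $\Re G>0$ on $\mathcal{C}$.

The argument of $\xi_n$ therefore increases along $\mathcal{C}$ by
$(j+\frac14)\pi$, up to an error smaller than $\pi/2$. As $\xi_n$ is
real at both ends of $\mathcal{C}$, the increase is exactly $j\pi$. By
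the symmetries $s\to\bar s$ and $s\to n-s$, the increase along the
whole boundary is $4j\pi$.
\end{proof}

Proposition \ref{alt:prp} yields a zero $n/2+i\gamma_l$ with
$\tau_{l-1}<\gamma_l<\tau_l$ for each $l\geq 1$. The $2j$ distinct
zeros $n/2\pm i\gamma_l$, $l\leq j$, lie in the square of Proposition
\ref{count:prp}. So they are simple, and the square contains no
further zeros. Letting $j\to\infty$ proves Theorem \ref{rh:thm}.

\section{Estimates for the $c$-function}\label{sec5}
Let $\Pi(z):=\Re((1+i)z)$, so $|\Pi(z)|\leq\sqrt2|z|$. The fact used
in Proposition \ref{alt:prp} is the following.

\begin{proposition}\label{deep:prp}
For $n\geq 6$ and $t$ sufficiently deep, $\Pi(c_n(n/2+it))>0$.
\end{proposition}

We prepare its proof with three lemmas, which concern the zeta
factors, the coefficients, and the rational factors in Eq.
\eqref{cfun}.

\begin{lemma}\label{zeta:lem}
Let $s=x+it$ with $t\geq 0$.

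(i) If $x\geq 3/2$ and $1-x\leq x'\leq x$, then
$|\xi(x'+it)|\leq|\xi(s)|$.

(ii) If $x\geq 3$ and $\epsilon:=\log(\zeta(x-1)/\zeta(x))$, then
\begin{equation*}
|Y_1(s)|\leq e^\epsilon\sqrt{\frac{2\pi}{|s-2|}},\qquad
-\tfrac12\arg(s-2)-\epsilon\leq\arg Y_1(s)\leq
-\tfrac12\arg(s-1)+\epsilon .
\end{equation*}
If $x>3$, then $|Y_2(s)|\leq 2\pi\zeta(x-2)/(|s-2|\zeta(x))$.

(iii) If $x=n/2\geq 3$, then
\begin{equation}\label{theta}
\vartheta_n(t)\leq\frac{n+2}{4}\arctan\frac{2t}{n}
+\frac t2\log\frac{|s|}{2\pi e}+\log\zeta(n/2).
\end{equation}
\end{lemma}
\begin{proof}
(i) We argue as in Ref. \cite{bru:roots}. Let
$\rho=\frac12+\eta+i\gamma$ be a zero of $\xi$, and put $a=x-\frac12$
and $\tau=t-\gamma$. Then
\begin{equation*}
|s-\rho|^2|s-1+\bar\rho|^2=(a^2+\tau^2-\eta^2)^2+4\eta^2\tau^2 .
\end{equation*}
Since $a\geq 1$ and $|\eta|\leq\frac12$, this does not increase when
$a$ is replaced by a real number of smaller modulus. The claim follows
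from the product formula.

(ii) With $z=s/2$ we have
\begin{equation*}
Y_1=\sqrt\pi\,\frac{\Gamma(z-\frac12)}{\Gamma(z)}
\frac{\zeta(s-1)}{\zeta(s)},\qquad
Y_2=\frac{2\pi}{s-2}\frac{\zeta(s-2)}{\zeta(s)} .
\end{equation*}
The Dirichlet series of $\log(\zeta(s-b)/\zeta(s))$ has nonnegative
coefficients, so its modulus is at most its value at $x$. The function
$\log|\Gamma|$ is convex along horizontal lines in the half-plane
$\Re z\geq\frac12$ \cite{ahe-rud:geometric}. Hence
$|\Gamma(z-\frac12)|^2\leq|\Gamma(z)|^2/|z-1|$. For the argument, let
$\psi=\Gamma'/\Gamma$. The function $\Im\psi$ is nonincreasing along
horizontal lines in the first quadrant, and its integral from $z$ to
$z+1$ equals $\arg z$. Its integral from $z-\frac12$ to $z$ thus lies
between $\frac12\arg(z-\frac12)$ and $\frac12\arg(z-1)$.

(iii) The first two terms come from the main terms of Stirling's
formula for $\log\Gamma(z)$. By Binet's formula the remainder is the
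Laplace transform of the positive decreasing function
$r\mapsto\sum_{k\geq 1}2/(r^2+4\pi^2k^2)$, so its imaginary part is
nonpositive. Moreover $|\arg\zeta(s)|\leq\log\zeta(x)$.
\end{proof}

For $k\geq 1$ and $p\geq 0$ we put
\begin{equation}\label{adef}
a_{k,p}:=\frac{1}{(p+1)!\,\beta_k}
\sum_{\substack{k_0,\ldots,k_p\geq 1\\ k_0+\cdots+k_p=k}}
\beta_{k_0}\cdots\beta_{k_p},
\end{equation}
and for $k\geq 2$ we put
$\lambda_k:=\kappa_{k,1}=\beta_{k-1}/\beta_k$. Inserting a factor
$k_0/k$ into the sum \eqref{adef} divides it by $p+1$. Therefore
\begin{equation}\label{arec}
a_{k,0}=1,\qquad a_{k,p}=\sum_{j=1}^{k-1}u_{k,j}a_{j,p-1},\qquad
a_{k,1}=\sideset{}{'}\sum_{1\leq b\leq k/2}\kappa_{k,b},
\end{equation}
where the term $b=k/2$ is halved. Table \ref{tab1} lists the values
obtained from Eqs. \eqref{Rdef}--\eqref{beta} and \eqref{arec} for
$k\leq 15$. (Because of the cancellation in Eq. \eqref{beta}, one
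should carry about twelve digits of $\hz(k)$ when checking the first
row.)

\begin{table}[ht]
\caption{Values correct to within one unit of the last digit. The
zeros are exact.}\label{tab1}
\begin{tabular}{c|rrrrrrr}
$k$&2&3&4&5&6&7&8\\ \hline
$\lambda_k$&42.375&21.346&15.578&12.803&11.058&9.765&8.691\\
$a_{k,1}$&21.19&21.35&19.50&17.51&15.62&13.84&12.16\\
$a_{k,2}$&0&150.8&166.3&150.0&127.2&104.5&83.7\\
$a_{k,3}$&0&0&587&710&645&527&404\\
\multicolumn{8}{c}{}\\
$k$&9&10&11&12&13&14&15\\ \hline
$\lambda_k$&7.722&6.795&5.874&4.948&4.024&3.133&2.321\\
$a_{k,1}$&10.54&8.99&7.49&6.07&4.74&3.55&2.55\\
$a_{k,2}$&65.1&48.9&35.1&23.8&15.1&8.8&4.7\\
$a_{k,3}$&294&202&130&77&41&20&8
\end{tabular}
\end{table}

Beyond the table we only need bounds. Let $\bar\lambda_k:=\lambda_k$
for $k\leq 15$, and $\bar\lambda_k:=k(k-1)/(\xi(k)-1)$ for $k\geq 16$.
Then $\lambda_k\leq\bar\lambda_k$ by Eq. \eqref{betaineq}, and
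\begin{equation}\label{lbar}
\bar\lambda_{16}<1.90,\quad\bar\lambda_{17}<1.21,\quad
\bar\lambda_{18}<0.742,\quad\bar\lambda_{23}<0.044,\quad
\bar\lambda_{30}<\tfrac{1}{3000}.
\end{equation}
Lemma \ref{zeta:lem}(ii) at $s=k+1$ gives
\begin{equation}\label{decay}
\frac{\bar\lambda_{k+1}}{\bar\lambda_k}\leq\frac{\hz(k)}{\hz(k+1)}
\leq\zeta(k)\sqrt{\frac{2\pi}{k-1}}<\frac23\qquad(k\geq 16).
\end{equation}
So the whole sequence $\bar\lambda_2,\bar\lambda_3,\ldots$ is
decreasing.

\begin{lemma}\label{coef:lem}
For $k\geq 16$ one has $a_{k,1}-\lambda_k\leq 0.07\lambda_k$. In
particular $a_{k,1}<2.04$.
\end{lemma}
\begin{proof}
We must bound the sum of
$\kappa_{k,b}/\lambda_k=\beta_b\lambda_{k-1}\cdots\lambda_{k-b+1}$
over $2\leq b\leq k/2$. For $b=2,\ldots,8$ these terms are at most
$\lambda_{15}\cdots\lambda_{17-b}/(\lambda_2\cdots\lambda_b)$, and
hence at most
\begin{equation*}
0.0549,\quad 0.0081,\quad 0.0021,\quad 0.0009,\quad 0.0005,\quad
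0.0003,\quad 0.0003 .
\end{equation*}
For $b\geq 9$ they are at most
$g_b:=v_b\bar\lambda_{b+1}\cdots\bar\lambda_{2b-1}$, by Eq.
\eqref{betaineq}. Here $g_9<0.0002$, since $v_9<1.45\cdot10^{-8}$.
Furthermore $g_{b+1}/g_b\leq\hz(b+1)\bar\lambda_{2b}\leq\frac12$. For
$b\leq 15$ this holds because $\hz(b+1)<0.54$ and
$\bar\lambda_{2b}<0.75$. For $b\geq 16$ it follows from
$\hz(b+1)\bar\lambda_{b+1}<1.01$ and Eq. \eqref{decay}. The total is
thus less than $0.0671+0.0004$.
\end{proof}

Iterating Eq. \eqref{qrec}, we write $q_k=1+q_{k,1}+q_{k,2}+\cdots$.
Here $q_{k,p}(y)$ is a linear combination of products of $p$ factors
$(y-j)^{-1}$, $1\leq j<k$, with nonnegative coefficients. By Eq.
\eqref{arec} these coefficients add up to $a_{k,p}$. For $t\geq 8$ let
\begin{gather*}
B(t):=1+\frac{21.4}{t}+\frac{167}{t(t-5.1)},\qquad
T_k(t):=\frac{a_{k,2}}{t(t-5.1)},\\
A_k(t):=\sqrt{1+\frac{a_{k,1}^2}{t^2}}+\frac{a_{k,3}}{t^2(t-5.1)} .
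\end{gather*}

\begin{lemma}\label{q:lem}
Let $|\Im y|\geq t>0$.

(i) For all $k$ one has $|q_k(y)|\leq\frac{t}{43}e^{43/t}$.

(ii) If $t\geq 8$, then $|q_k(y)|\leq B(t)$ for all $k$, and
$|q_k(y)-1-q_{k,1}(y)|\leq T_k(t)$ for $k\leq 15$.

(iii) If $t\geq 13$, $k\leq 15$, and $-t\leq\Re(y-j)\leq 0$ for
$1\leq j<k$, then $|q_k(y)|\leq A_k(t)$.
\end{lemma}
\begin{proof}
In all cases $|q_{k,p}(y)|\leq a_{k,p}t^{-p}$.

(i) Table \ref{tab1} and Lemma \ref{coef:lem} show that
$\sum_j\beta_j\beta_{k-j}=2a_{k,1}\beta_k\leq 43\beta_k$ for all $k$.
Repeated use of this inequality in Eq. \eqref{adef} gives
$a_{k,p}\leq 43^p/(p+1)!$.

(ii) For $k\leq 15$ the table shows that $a_{k,3}\leq 5.1a_{k,2}$. By
Eq. \eqref{arec} it follows that $a_{k,p+1}\leq 5.1a_{k,p}$ for all
$p\geq 2$. This proves both bounds for $k\leq 15$. For $k\geq 16$,
induction and Eq. \eqref{qrec} give
$|q_k(y)|\leq 1+2.04B(t)/t\leq B(t)$.

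(iii) By conjugation we may assume that $\Im y>0$. Each factor
$(y-j)^{-1}$ then has argument in $[-3\pi/4,-\pi/2]$ and real part at
least $-1/(2t)$. A product of two such factors lies in the closed
second quadrant. Hence $z:=1+q_{k,1}+q_{k,2}$ satisfies
\begin{equation*}
1-\frac{a_{k,1}}{2t}-\frac{a_{k,2}}{t^2}\leq\Re z\leq 1,\qquad
-\frac{a_{k,1}}{t}\leq\Im z\leq\frac{a_{k,2}}{t^2}.
\end{equation*}
For $t\geq 13$ the table now gives $|\Re z|\leq 1$ and
$|\Im z|\leq a_{k,1}/t$. The terms with $p\geq 3$ are summed as in
part (ii).
\end{proof}

We turn to the proof of Proposition \ref{deep:prp}. For each $n$ we
specify a number $t_n$ with
\begin{equation*}
\vartheta_n(t_n)<5\pi/4=3.9269\ldots,
\end{equation*}
so that $t_n<\tau_1$. We then show that $\Pi(c_n(s))>0$ for all
$s=n/2+it$ with $t\geq t_n$.

\subsection*{The ranks $6\leq n\leq 16$}
Here $t_n$ is taken from Table \ref{tab2}, whose third column is the
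bound \eqref{theta}. Notice that $t_n\geq 13>n/2$. We treat the first
term of $c_n$ \eqref{cfun}, the term $b=1$, and the terms $b\geq 2$ in
turn.

\emph{The first term.} With $d_j:=n/2-1-j$ we have
\begin{equation*}
\Pi(q_{m,1}(s-1))=\frac1t\sum_{j=1}^{m-1}u_{m,j}f(d_j/t),\qquadf(r):=\frac{1+r}{1+r^2}.
\end{equation*}
Now $f(r)\geq 1$ for $0\leq r\leq 1$, and $f(r)\geq 1-\frac54|r|$ for
$r\leq 0$. The negative $d_j$ occur for $j=m-b$ with $b\leq m/2$. For
these, $u_{m,j}|d_j|=\kappa_{m,b}\,b(n/2-b)/m$. This is at most
$\kappa_{m,b}n^2/(16m)$, and at most half as much if $b=m/2$. So their
sum is at most $a_{m,1}n^2/(16m)$. Lemma \ref{q:lem}(ii) then gives
$\Pi(q_m(s-1))\geq 1+(1-h)a_{m,1}/t$, where
\begin{equation*}
h:=\frac{5n^2}{64\,m\,t_n}+\frac{\sqrt2\,a_{m,2}}{a_{m,1}(t_n-5.1)} .
\end{equation*}
Since $h<1$ by Table \ref{tab2}, we conclude that
\begin{equation}\label{term0}
\Pi(q_m(s-1))\geq 1 .
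\end{equation}

\emph{The term $b=1$.} Let $\epsilon:=\log(\zeta(n/2-1)/\zeta(n/2))$
and $\delta(t):=\epsilon+(3n-2)/(4t)$. By Lemma \ref{zeta:lem}(ii),
\begin{equation*}
|Y_1|\leq y_1:=e^\epsilon\sqrt{2\pi/t_n},\qquad
\arg(-Y_1/s)=\frac\pi4+\alpha\quad\text{with}\quad
-\epsilon\leq\alpha\leq\delta(t).
\end{equation*}
The term in question contributes
$\sqrt2\lambda_m|Y_1/s|\Re\bigl(ie^{i\alpha}q_{m-1}(s-2)\bigr)$ to
$\Pi(c_n(s))$. The factors occurring in $q_{m-1,1}(s-2)$ are of the
form $(d+it)^{-1}$ with $1-n/2\leq d\leq n/2-3$. Upon setting
$\phi=\arctan(d/t)$ we find
\begin{equation*}
\Re\frac{ie^{i\alpha}}{d+it}=\frac{\cos(\alpha+\phi)\cos\phi}{t}
\geq\frac{\mu}{t},\qquad
\mu:=\cos\Bigl(\delta(t_n)+\frac{n-6}{2t_n}\Bigr)
\cos\Bigl(\frac{n-2}{2t_n}\Bigr),
\end{equation*}
where the angles in $\mu$ are smaller than $1.3$. Therefore
\begin{equation*}
-\Re\bigl(ie^{i\alpha}q_{m-1}(s-2)\bigr)\leq
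\delta(t)+T_{m-1}(t)-\mu\,a_{m-1,1}/t .
\end{equation*}
The right side equals $\epsilon+F(t)/t$ with $F$ decreasing. So it
does not exceed
\begin{equation*}
\nu:=\max\bigl\{\epsilon,\ \delta(t_n)+T_{m-1}(t_n)
-\mu\,a_{m-1,1}/t_n\bigr\},
\end{equation*}
and the contribution of this term is at least
$-\sqrt2\lambda_my_1\nu/t_n$.

\emph{The terms $2\leq b\leq m/2$.} We use Lemma \ref{zeta:lem}(i) to
compare $\xi(s-b)$ with $\xi(s-1)$ if $n\leq 7$, and with $\xi(s-2)$
if $n\geq 8$. In combination with Lemma \ref{zeta:lem}(ii) this yields
$|Y_b|\leq y_2$, where
\begin{equation*}
y_2:=\begin{cases}
\displaystyle y_1\Bigl(1+\frac{(n-2)^2}{4t_n^2}\Bigr)
&\text{if}\ n\leq 7,\\[2ex]
\displaystyle\frac{2\pi}{t_n}\,\frac{\zeta(n/2-2)}{\zeta(n/2)}
\Bigl(1+\frac{(n-4)^2}{4t_n^2}\Bigr)&\text{if}\ n\geq 8 .
\end{cases}
\end{equation*}
Lemma \ref{q:lem}(iii) applies to $q_b(b-s)$. For $n\leq 8$ it applies
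to $q_{m-b}(s-b-1)$ as well. The product of these two factors thus has
modulus at most
\begin{equation*}
K:=\begin{cases}A^2&\text{if}\ n\leq 8,\\
A\,B(t_n)&\text{if}\ n\geq 9,\end{cases}
\qquad\text{where}\quad A:=\max_{2\leq k\leq n-3}A_k(t_n).
\end{equation*}
(The maximum is attained at $k=3$ for $n=6$, and at $k=4$ otherwise.)

Adding these contributions to Eq. \eqref{term0}, we arrive at
\begin{equation*}
\Pi(c_n(s))\geq 1-H,\qquad
H:=\frac{\sqrt2}{t_n}\bigl(\lambda_my_1\nu
+(a_{m,1}-\lambda_m)y_2K\bigr).
\end{equation*}
Table \ref{tab2} shows that $H<1$ in all eleven cases.

\begin{table}[ht]
\caption{The choice of $t_n$ for $6\leq n\leq 16$. All entries to the
right of $t_n$ are upper bounds.}\label{tab2}
\begin{tabular}{r|l|ccccccc}
$n$&$t_n$&$\vartheta_n(t_n)$&$h$&$y_1$&$y_2$&$\nu$&$K$&$H$\\ \hline
6&18.5&3.87&0.94&0.798&0.807&0.314&2.34&0.93\\
7&18&3.87&0.94&0.704&0.718&0.230&2.62&0.82\\
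8&17.5&3.89&0.91&0.666&0.553&0.230&2.74&0.63\\
9&17&3.92&0.87&0.650&0.481&0.270&5.23&0.86\\
10&16&3.70&0.86&0.655&0.472&0.360&5.90&0.86\\
11&15.5&3.74&0.81&0.656&0.469&0.440&6.30&0.78\\
12&15&3.77&0.75&0.660&0.478&0.520&6.77&0.69\\
13&14.5&3.81&0.68&0.667&0.496&0.610&7.31&0.60\\
14&14&3.83&0.60&0.676&0.521&0.710&7.95&0.51\\
15&13.5&3.85&0.52&0.687&0.554&0.810&8.70&0.41\\
16&13&3.87&0.45&0.699&0.595&0.910&9.59&0.32
\end{tabular}
\end{table}

\subsection*{The ranks $n\geq 17$}
For $n\leq 30$ we take $t_n$ from Table \ref{tab3} and put
$B:=B(t_n)$. For $n\geq 31$ we take
\begin{equation*}
t_n:=\frac{7}{\log(n/10)}\leq\frac n5,\qquad
B:=\frac{t_n}{43}\Bigl(\frac n{10}\Bigr)^{43/7}.
\end{equation*}
By Lemma \ref{q:lem}, in both cases $|q_k(y)|\leq B$ whenever
$|\Im y|\geq t_n$. For $t\geq t_n$ one also has $|s|\geq 13.7$ and
$|s-2|\geq 12$. The three parts of $c_n$ are now estimated as follows.

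In the recurrence \eqref{qrec} for $q_m(s-1)$ we may drop the term
$j=1$, because $\Pi(1/(s-2))>0$. By Lemma \ref{coef:lem} the remaining
coefficients add up to
$a_{m,1}-\lambda_m+\lambda_m/m\leq 0.14\lambda_m$. Hence
$\Pi(q_m(s-1))\geq 1-0.14\sqrt2\lambda_mB/t_n$.

For the term $b=1$, Lemma \ref{zeta:lem}(ii) gives
$|Y_1/s|\leq 0.054$, and Eq. \eqref{qrec} gives
$|q_{m-1}(s-2)|\leq 1+2.6B/t_n$.

For $b\geq 2$, Lemma \ref{zeta:lem}(i) gives
$|Y_b/s|\leq|s|/t^2\leq|n/2+it_n|/t_n^2$. The coefficients of these
terms add up to at most $0.07\lambda_m$.

It follows that $\Pi(c_n(s))\geq 1-H_n$, where
\begin{equation}\label{Hn}
H_n:=\sqrt2\,\bar\lambda_{n-1}\Bigl(0.06+0.29\frac{B}{t_n}
+0.07\,|n/2+it_n|\,\frac{B^2}{t_n^2}\Bigr).
\end{equation}

\begin{table}[ht]
\caption{The choice of $t_n$ for $17\leq n\leq 30$. All entries to the
right of $t_n$ are upper bounds.}\label{tab3}
\begin{tabular}{c|r|ccccc}
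$n$&$t_n$&$\vartheta_n(t_n)$&$\bar\lambda_{n-1}$&$B/t_n$&
$|n/2+it_n|$&$H_n$\\ \hline
17--18&12&3.87&1.900&0.401&15.00&0.93\\
19--23&10&3.91&0.742&0.655&15.24&0.75\\
24--30&8&3.91&0.044&1.360&17.00&0.17
\end{tabular}
\end{table}

Table \ref{tab3} settles the ranks $n\leq 30$. For its third column it
is enough to evaluate the first two terms of Eq. \eqref{theta} at the
largest $n$ in each range and to add $0.003$. Indeed, the argument of
$\Gamma(1+s/2)$ increases with $\Re s$, and $\log\zeta(n/2)<0.003$.

Finally, let $n\geq 31$. Then $|n/2+it_n|\leq 0.54n$, and Eq.
\eqref{theta} gives
\begin{equation*}
\vartheta_n(t_n)\leq\frac{t_n}{n}+\frac{t_n}{2}\log\frac n{10}+0.003
<3.71 .
\end{equation*}
Replace $|n/2+it_n|$ by $0.54n$ in Eq. \eqref{Hn}. At $n=31$ we have
$B/t_n<24.3$, so the resulting bound is less than $0.34$ by Eq.
\eqref{lbar}. On passing from $n$ to $n+1$, the bracket grows by a
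factor of at most $(32/31)^{93/7}<1.53$. At the same time
$\bar\lambda_{n-1}$ is multiplied by less than $0.47$, by Eq.
\eqref{decay}. Hence $H_n<1$ for all $n\geq 31$. This completes the
proof of Proposition \ref{deep:prp}, and with it that of Theorem
\ref{rh:thm}.

\end{document}
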